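\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.25in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\CPbar}{\overline{\mathbb{CP}^2}}
\newcommand{\RP}{\mathbb{RP}^3}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\img}{\operatorname{im}}
\newcommand{\nuK}{\nu^\sharp_{\K}}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title{Framed instanton homology, Dehn filling, and parity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
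We prove that for any compact oriented 3-manifold with torus boundary and any coefficient field, the dimension of the framed instanton homology of a Dehn filling is, with finitely many exceptions, a weighted sum of distances from the filling slope to finitely many fixed slopes. In characteristic zero only the rational longitude can be an exception, and every other slope which is nullhomologous mod 2 has even weight. For knots in $S^3$ this specializes to Baldwin and Sivek's theorem that $\nu^\sharp$ is zero or odd. In characteristic $p>2$, we show that $\nu^\sharp$ is odd or a multiple of $2p$. We deduce that in characteristic zero the dimension of the framed instanton homology of any rational homology sphere is independent of the bundle, and that instanton L-space filling slopes form an interval.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Baldwin and Sivek showed that two integers control the size of the framed instanton homology of the Dehn surgeries on a knot in $S^3$. They worked in characteristic zero, and Li and Ye recently removed this restriction:

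\begin{theorem}[{\cite[Theorem~1.1]{BS21}, \cite[Theorem~1.1]{LY25}}]\label{thm:known}
For every knot $K\subset S^3$ and field $\K$, there are integers $\nuK(K)$ and $r_\K(K)$ such that
\[ \dim I^\#(S^3_{a/b}(K);\K)=b\cdot r_\K(K)+|a-b\,\nuK(K)| \]
for all coprime $a,b$ with $b>0$, except possibly when $a/b=\nuK(K)$ is an even integer.
\end{theorem}

The main theorem of \cite{BS22} says that in characteristic zero, $\nuK(K)$ is zero or odd. Over $\Z/2$, Ghosh and Miller Eismeier \cite{GM25} found instead that it is always a multiple of $4$. To our knowledge no general constraint on its parity was known in odd characteristic. All of these results concern knots in $S^3$, although it is noted in \cite[\S6]{BS22} that the dimension formula extends to homology spheres with one-dimensional $I^\#$.

In this paper, we extend both the dimension formula and the parity theorem to arbitrary knots in arbitrary closed oriented 3-manifolds, and we obtain a parity theorem in odd characteristic which is new even for knots in $S^3$.

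Fix a field $\K$, a compact, connected, oriented 3-manifold $M$ whose boundary is a torus $T$, and a possibly empty multicurve $\omega$ in the interior of $M$. Given a slope $\alpha$ on $T$, let $c_\alpha$ be the core of the solid torus in the Dehn filling $M(\alpha)$, and write
\[ I_\epsilon(\alpha)=I^\#(M(\alpha),\omega+\epsilon c_\alpha;\K),\qquad \epsilon\in\Z/2. \]
Let $\Delta(\alpha,\gamma)$ denote the distance between two slopes, and let $\lambda$ be the rational longitude, which is the unique slope that vanishes in $H_1(M;\Q)$. The order $d(\alpha)$ of $c_\alpha$ in $H_1(M(\alpha);\Z)$ is finite exactly when $\alpha\neq\lambda$.

\begin{theorem}\label{thm:dimension}
There are unique functions $m,e_0,e_1$ from the set of slopes to $\Z_{\geq0}$, with $m$ finitely supported and $e_0+e_1\leq m$, such that
\[ \dim I_\epsilon(\alpha)=\sum_\gamma m(\gamma)\,\Delta(\alpha,\gamma)+2e_\epsilon(\alpha) \]
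for all $\alpha$ and $\epsilon$. If $\K$ has characteristic zero, then $e_0(\alpha)=e_1(\alpha)=0$ for all $\alpha\neq\lambda$.
\end{theorem}

We call $m(\alpha)$ the \emph{weight} of $\alpha$. We say that $\alpha$ is \emph{exceptional} if $e_0(\alpha)+e_1(\alpha)>0$, and that it is \emph{even} if it vanishes in $H_1(M;\Z/2)$. Our main result constrains the weights of even slopes.

\begin{theorem}\label{thm:parity}
Let $\alpha$ be an even slope.
\begin{enumerate}
\item If $\alpha$ is not exceptional, then $m(\alpha)$ is even.
\item If $\K$ has characteristic zero and $\alpha\neq\lambda$, then $m(\alpha)$ is even.
\item If $\K$ has characteristic $p>2$, and $d(\alpha)$ is finite and prime to $p$, then $m(\alpha)\neq1$.
\end{enumerate}
\end{theorem}

When $M$ is the exterior of a knot in an integer homology sphere, the slope $a/b$ is even if and only if $a$ is, and $d(a/b)=|a|$ for $a\neq0$. Listing the slopes other than $\infty$ according to their weights, and writing $r=m(\infty)$, we get the following.

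\begin{corollary}\label{cor:zhs}
Let $K$ be a knot in an integer homology sphere $Y$. There are an integer $r\geq0$ and a finite list of reduced fractions $a_i/b_i$, with $b_i>0$ and $\sum b_i=\dim I^\#(Y;\Q)$, such that
\[ \dim I^\#(Y_{a/b}(K);\Q)=b\,r+\sum_i|ab_i-ba_i| \]
for all reduced $a/b\neq0$ with $b>0$. Each nonzero fraction with even numerator occurs an even number of times in the list.
\end{corollary}

For $Y=S^3$ the list has only one entry, which must therefore be zero or odd; this is \cite[Theorem~1.2]{BS22}. The same reasoning applies in odd characteristic:

\begin{corollary}\label{cor:nu}
If $\K$ has characteristic $p>2$, then for every knot $K\subset S^3$, the invariant $\nuK(K)$ is either odd or divisible by $2p$.
\end{corollary}

\begin{proof}
Let $M$ be the exterior of $K$, with $\omega$ empty. Since
\[ 1=\dim I^\#(S^3;\K)=\sum_\gamma m(\gamma)\Delta(\infty,\gamma)+2e_0(\infty), \]
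exactly one slope other than $\infty$ has positive weight, and it is an integer of weight $1$. Comparing Theorems~\ref{thm:known} and \ref{thm:dimension} identifies this integer as $\nuK(K)$. If it is even and nonzero, then it is divisible by $p$, by Theorem~\ref{thm:parity}(3).
\end{proof}

\begin{remark}
Over $\Q$, the odd slope $1$ has weight $1$ for the right-handed trefoil, and the longitude has weight $1$ for the unknot, so neither hypothesis on $\alpha$ in Theorem~\ref{thm:parity}(2) can be dropped. Li and Ye \cite[\S1]{LY25} ask whether $\nuK=\nu^\sharp_{\mathbb C}$ whenever the characteristic is not $2$. Corollary~\ref{cor:nu} is evidence for this, but we do not know whether nonzero multiples of $2p$ actually occur.
\end{remark}

\subsection{Dependence on the bundle}

The following was proved in \cite[Theorem~7.1]{BS22} for rational homology spheres which arise by surgery on a knot in $S^3$.

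\begin{theorem}\label{thm:bundle}
If $Y$ is any rational homology sphere, then $\dim I^\#(Y,\omega;\Q)$ does not depend on $\omega$. More generally, if $Y$ is any closed, connected, oriented 3-manifold and $K\subset Y$ is a knot of finite order in $H_1(Y;\Z)$, then
\[ \dim I^\#(Y,\omega;\Q)=\dim I^\#(Y,\omega+K;\Q). \]
\end{theorem}

\begin{proof}
Apply Theorem~\ref{thm:dimension} to the exterior of $K$, noting that the meridian is not the rational longitude. For the first claim, every class in $H_1(Y;\Z/2)$ is represented by a knot, and in a rational homology sphere every knot has finite order.
\end{proof}

Theorem~\ref{thm:bundle} fails over $\Z/2$, by \cite{LY25,GM25}.

\subsection{Instanton L-space fillings}

A rational homology sphere $Y$ satisfies $\dim I^\#(Y;\Q)\geq|H_1(Y;\Z)|$ by \cite[Corollary~1.4]{Sca15}, and is an \emph{instanton L-space} if equality holds. The Heegaard Floer counterpart of the next result is due to Rasmussen and Rasmussen \cite{RR17}.

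\begin{theorem}\label{thm:interval}
The set of slopes $\alpha$ for which $M(\alpha)$ is an instanton L-space is empty, or a single slope, or a closed interval with rational endpoints which does not contain $\lambda$, or the set of all slopes other than $\lambda$.
\end{theorem}

\begin{proof}
We may assume that $b_1(M)=1$, so that $|H_1(M(\alpha))|=D\cdot\Delta(\alpha,\lambda)$ for some constant $D>0$ and all $\alpha\neq\lambda$. Complete $\lambda$ to a basis $\lambda',\lambda$ of $H_1(T)$, and write each $\alpha\neq\lambda$ as $q_\alpha(\lambda'+u_\alpha\lambda)$, where $q_\alpha=\Delta(\alpha,\lambda)$ and $u_\alpha\in\Q$. Theorem~\ref{thm:dimension} gives $\dim I^\#(M(\alpha);\Q)=q_\alpha h(u_\alpha)$, where
\[ h(u)=m(\lambda)+\sum_{\gamma\neq\lambda}m(\gamma)\,q_\gamma\,|u-u_\gamma|. \]
Thus $h\geq D$, and the L-space slopes are those with $h(u_\alpha)=D$. Either $h$ is constant, or it attains its minimum on a compact interval, possibly a point, whose endpoints are among the $u_\gamma$.
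\end{proof}

\subsection{Relation to earlier work}

The shape of Theorems~\ref{thm:dimension} and \ref{thm:parity} is suggested by Heegaard Floer homology. There the weights count straight segments of the immersed curves of Hanselman, Rasmussen, and Watson \cite{HRW24}, and parity reflects the symmetry of these curves \cite{HRW22}. We use no such invariant. In the instanton setting, Li and Ye \cite{LY22} have a mapping cone formula over $\mathbb C$ for integral surgeries on rationally nullhomologous knots, which we do not use either.

Our inputs are the surgery exact triangle and the behavior of cobordism maps near embedded spheres. Spheres are used to study surgeries in \cite{BS21}, and the relations for spheres of square $-1$ and $-2$ are the basis of \cite{LY25}, where the latter relation is traced to \cite{CDX20,DML24}. The computation in Section~\ref{sec:exceptional} is a variant of the blow-up calculations of \cite[\S7]{BS23}. The $\Z/4$ grading is used to compare bundles in \cite{LY25}, and Daemi, Lidman, Miller Eismeier, and Saveliev \cite{DLMS26} derive a periodicity theorem from two bundles on one 2-handle cobordism; Section~\ref{sec:parity} rests on the same idea.

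What allows us to leave $S^3$ is the observation that the integral surgeries on any knot, taken with both bundles, form a graded module over $\K[x,y]$ of a very restricted type. The weights are read off from this module, and a descent on the Farey tree then assembles them into a formula for all slopes.

\subsection*{Organization}

Section~\ref{sec:maps} collects the relations among cobordism maps that we need. In Section~\ref{sec:integral} we study integral surgeries and define $m$, $e_0$, and $e_1$. We prove the formula of Theorem~\ref{thm:dimension} in Section~\ref{sec:formula}, and its last assertion in Section~\ref{sec:exceptional}. We prove Theorem~\ref{thm:parity} in Section~\ref{sec:parity}.

\section{Cobordism maps between Dehn fillings}\label{sec:maps}

In this section we recall some standard properties of $I^\#$ and apply them to cobordisms between fillings of $M$. Coefficients are in $\K$ throughout.

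\subsection{Background}

Framed instanton homology assigns a finite-dimensional, relatively $\Z/4$-graded vector space $I^\#(Y,\omega)$ to a closed, connected, oriented 3-manifold with a mod 2 one-cycle $\omega$. A cobordism $W$ with a \emph{bundle set} $w$, meaning a mod 2 two-chain whose boundary is the given pair of one-cycles, induces a homogeneous map $I^\#(W,w)$. These maps are well-defined and functorial up to sign, and are invariant under diffeomorphisms rel boundary; see \cite[\S4]{KM11}, \cite[\S7]{Sca15}, and \cite[\S2]{LY25}. They also depend on a framed arc joining the ends of $W$, which for us is always a fixed product arc away from the regions being modified. We use the following facts.

\begin{enumerate}
\item[(F1)] Let $w,w'$ have the same boundary, and let $\xi=[w+w']\in H_2(W;\Z/2)$. If $\xi=0$, then $I^\#(W,w)=\pm I^\#(W,w')$ \cite[\S2]{LY25}. In particular, a two-chain in $Y$ with boundary $\omega+\omega'$, inserted into a product cobordism, induces an isomorphism $I^\#(Y,\omega)\cong I^\#(Y,\omega')$.
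\item[(F2)] In general, the degrees of $I^\#(W,w)$ and $I^\#(W,w')$ differ by $2\,\xi\cdot\xi\pmod 4$. This is the index formula: the two indices differ by $-2$ times the difference of the relative Pontryagin numbers, and that difference is congruent to $\xi\cdot\xi$ mod 2. Compare \cite[Proposition~7.1]{Sca15}.
\item[(F3)] Floer's excision theorem gives $I^\#(Y\#Y',\omega+\omega')\cong I^\#(Y,\omega)\otimes I^\#(Y',\omega')$; see \cite[\S5]{KM11} and \cite[\S7]{Sca15}. Moreover, $\dim I^\#(\RP,\omega')\geq2$ for every $\omega'$, by the Euler characteristic formula \cite[Corollary~1.4]{Sca15}.
\item[(F4)] If $w$ avoids the blow-up region, then $I^\#(W\#\CPbar,w)=\pm I^\#(W,w)$ over any field \cite[\S4]{LY25}.
\end{enumerate}

In Section~\ref{sec:exceptional} only, we also use the maps $I^\#(W,w;h_1\cdots h_j)$ obtained by cutting down moduli spaces by the classes $\mu(h_i)=-\frac14p_1/h_i$, for $h_i\in H_2(W;\Z)$; see \cite{Don02,BS23}. They are symmetric and multilinear in the $h_i$, with one overall sign ambiguity for each $(W,w)$, and they satisfy the usual composition law. We use them for all $j$ in characteristic zero, and \emph{only for $j=1$} in odd characteristic. In the latter case the moduli spaces involved have dimension at most $3$, so there is no bubbling, and the construction takes place over $\Z[\frac12]$. In these two settings we have the first terms of the odd blow-up formula \cite{Kot91,FS96}:

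\begin{enumerate}
\item[(F5)] If $E$ is the exceptional sphere and $z$ is a product of classes from $H_2(W)$, then
\[ I^\#(W\#\CPbar,w+E;z)=0,\qquad I^\#(W\#\CPbar,w+E;zE)=\pm I^\#(W,w;z). \]
\end{enumerate}

We recall the reason for (F5), since it shows that no division by an odd prime is involved. After stretching the connected sum neck, the only solution on $\CPbar$ which can contribute is the unobstructed reducible with $p_1=-1$. Gluing it to a solution on $W$ produces a 2-sphere $SO(3)/SO(2)$ of solutions. The class $\mu(E)$ evaluates to $\pm1$ on this sphere, and $\mu(h)$ evaluates to zero for $h\in H_2(W)$.

\subsection{Relations among the surgery maps}

We represent slopes by primitive classes in $H_1(T)$, and write $M(\alpha)=M\cup V_\alpha$. If $\Delta(\alpha,\beta)=1$, then attaching a 2-handle along $c_\alpha$ with framing $\beta$ gives a cobordism $W_{\alpha\beta}\colon M(\alpha)\to M(\beta)$. We view it as
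\[ W_{\alpha\beta}=(M\times[0,1])\cup B^4,\qquad \partial B^4=V_\alpha\cup(T\times[0,1])\cup V_\beta. \]
The curves $c_\alpha$ and $c_\beta$ form a Hopf link in $\partial B^4$. They bound the core $D_\alpha$ and cocore $D_\beta$ of the handle, which meet once. For \emph{labels} $i,j\in\Z/2$, we define
\[ \Phi^{ij}_{\alpha\beta}=I^\#\big(W_{\alpha\beta},\ \omega\times[0,1]+iD_\alpha+jD_\beta\big)\colon I_i(\alpha)\to I_j(\beta). \]
Since $H_2(B^4)=0$, any bundle set with the same boundary and the same restriction to $M\times[0,1]$ gives the same map up to sign.

Choose the sign of the intersection form $\det$ on $H_1(T)$ so that when $\det(\alpha,\beta)=1$ and $c_\alpha$ is framed by $\beta$, the slope $\alpha+\beta$ corresponds to $(+1)$-surgery. We then call the ordered triple of slopes $(\alpha,\beta,\alpha+\beta)$ a \emph{triad}. Cyclic permutations of triads are triads.

\begin{lemma}\label{lem:relations}
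Let $(\alpha,\beta,\gamma)$ be a triad, and let $i,j,k\in\Z/2$.
\begin{enumerate}
\item If $i+j+k=1$, then there is an exact triangle
\[ \cdots\to I_i(\alpha)\xrightarrow{\Phi^{ij}_{\alpha\beta}}I_j(\beta)\xrightarrow{\Phi^{jk}_{\beta\gamma}}I_k(\gamma)\xrightarrow{\Phi^{ki}_{\gamma\alpha}}I_i(\alpha)\to\cdots. \]
\item If $i+j+k=0$, then $\Phi^{jk}_{\beta\gamma}\Phi^{ij}_{\alpha\beta}=\pm\Phi^{ik}_{\alpha\gamma}$.
\item For all labels, $\Phi^{ji}_{\beta\alpha}\Phi^{kj}_{\gamma\beta}=0$.
\item Suppose that $\det(\alpha,\beta)=1$, and let $\beta'=\beta+\alpha$ and $\beta''=\beta+2\alpha$. If $i+k=1$, then
\[ \Phi^{0k}_{\beta'\beta''}\Phi^{i0}_{\beta\beta'}=\pm\,\Phi^{1k}_{\beta'\beta''}\Phi^{i1}_{\beta\beta'}. \]
\end{enumerate}
\end{lemma}

\begin{proof}
When exactly one label is $1$, part (1) is Floer's exact triangle, in the form given by Scaduto \cite[Theorem~2.1 and \S7.5]{Sca15}; see also \cite[\S3]{LY25}. For the labels $(1,1,1)$, apply the case $(0,0,1)$ after adding to $\omega$ a curve of slope $\gamma$ parallel to $T$. Mod 2, this curve is homologous to the core in $V_\alpha$ and in $V_\beta$, and to zero in $V_\gamma$. The resulting isomorphisms from (F1) intertwine the cobordism maps, because $H_2(B^4)=0$.

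For the other parts, consider a composite $W_{\alpha_0\alpha_1}\cup W_{\alpha_1\alpha_2}$ with labels $i_0,i_1,i_2$. The two 4-balls together form a disk bundle over the sphere $S$ made of the first cocore and the second core. Its Euler number is the difference between the framings $\alpha_2$ and $\alpha_0$ of $c_{\alpha_1}$, which is $-1$ in (2), $+1$ in (3), and $-2$ in (4). In this disk bundle, the bundle set $w$ consists of $i_1S$ and $i_0+i_2$ fibers, so
\begin{equation}\label{eq:wS}
w\cdot S\equiv i_0+i_2+i_1\,(S\cdot S)\pmod2.
\end{equation}

In (2), the disk bundle is $B^4\#\CPbar$, so that
\begin{equation}\label{eq:blowdown}
W_{\alpha\beta}\cup W_{\beta\gamma}\cong W_{\alpha\gamma}\#\CPbar
\end{equation}
by a diffeomorphism which is the identity on $M\times[0,1]$ and on the boundary. By \eqref{eq:wS}, for any labels the bundle set is homologous rel boundary to that of $\Phi^{ik}_{\alpha\gamma}$ plus $(i+j+k)S$. Now (2) follows from (F4).

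In (3), the composite likewise has a $\CP$ summand. Its map thus factors through the map of $(Y\times[0,1])\#\CP$, where $Y=M(\gamma)$, and where the bundle set is a product $\omega'\times[0,1]$ plus a multiple of the line. This cobordism is the trace of $(+1)$-surgery on an unknot in a ball in $Y$. By (1), its map fits into an exact triangle in which two groups are isomorphic to $I^\#(Y,\omega')$ and the third is $I^\#(Y\#\RP,\omega'+\omega'')$, for some $\omega''\subset\RP$. The third group has dimension at least $2\dim I^\#(Y,\omega')$ by (F3), so the map is zero.

In (4), the two bundle sets differ by $S$, and $w\cdot S$ is odd by \eqref{eq:wS}. The Dehn twist about the $(-2)$-sphere $S$ is supported near $S$, and it changes $w$ by $(w\cdot S)S$ in mod 2 homology. It therefore identifies the two maps up to sign.
\end{proof}

\section{The module of integral surgeries}\label{sec:integral}

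In this section we fix a slope $\alpha$ and study the fillings at distance one from it. We first isolate the algebra.

\subsection{Modules with two commuting maps}

Let $B=\bigoplus_{n\in\Z}B_n$ be a graded $\K[x,y]$-module, where $x$ and $y$ have degree $1$ and each $B_n$ is finite-dimensional. As a graded $\K[x]$-module, $B$ is a direct sum of interval modules, uniquely up to isomorphism \cite{CB15}. Here the module of an interval $J\subset\Z$ has one generator in each degree $n\in J$, and $x$ sends each generator to the next, or to zero if there is none. We call the intervals which appear the \emph{$x$-bars} of $B$. The length of a bar is its cardinality, and a bar equal to $\Z$ is \emph{full}.

\begin{lemma}\label{lem:bars}
Suppose that there is an integer $a$ such that for all $n$:
\begin{enumerate}
\item[(a)] $y$ maps $\ker(x|_{B_n})$ onto $\ker(x|_{B_{n+1}})$;
\item[(b)] $y$ induces an injection $B_n/xB_{n-1}\to B_{n+1}/xB_n$;
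\item[(c)] $\dim\ker(x|_{B_n})+\dim(B_{n+1}/xB_n)=a$.
\end{enumerate}
Then for each $j\geq1$, the number $f_j$ of $x$-bars of length $j$ which start at $n$ is independent of $n$. Let $t=\sum_jf_j$ and $\ell=\sum_jjf_j$, and let $s$ be the number of full $x$-bars. Then:
\begin{enumerate}
\item Both $\ker(x|_{B_n})$ and $B_n/xB_{n-1}$ have dimension at least $t$, and the former has dimension exactly $t$ for $n\gg0$.
\item There are integers $\nu_1,\dots,\nu_N$, where $N=a-2t$, such that for all $n$,
\[ \dim B_n=\ell+s+\sum_{i=1}^N|n-\nu_i|. \]
\item There are at least $\ell$ full $y$-bars.
\end{enumerate}
\end{lemma}

\begin{proof}
We first show by induction on $j$ that
\begin{equation}\label{eq:onto}
y\big(\ker(x^j|_{B_n})\big)=\ker(x^j|_{B_{n+1}})\quad\text{for all }n.
\end{equation}
The case $j=1$ is (a). Let $u\in B_{n+1}$ satisfy $x^ju=0$. By induction, $xu=yv$ for some $v\in B_{n+1}$ with $x^{j-1}v=0$. By (b) we can write $v=xv'$, and then $x^jv'=0$ and $x(u-yv')=0$. By (a), we have $u-yv'=yv''$ with $xv''=0$. Thus $u=y(v'+v'')$, which proves \eqref{eq:onto}.

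The number of $x$-bars of length at most $j$ starting at $n$ is the dimension of the image of $\ker(x^j|_{B_n})$ in $B_n/xB_{n-1}$. By \eqref{eq:onto} and (b), $y$ maps this image isomorphically onto the corresponding image in degree $n+1$. So $f_j$ is independent of $n$. It follows that $t$ finite bars start at each integer, $t$ end there, and $\ell$ contain it. In particular, $t$ and $\ell$ are finite.

Let $d_n$ and $u_n$ be the numbers of bars equal to $(-\infty,n]$ and $[n,\infty)$, respectively. Then
\[ \dim\ker(x|_{B_n})=t+d_n,\qquad\dim(B_n/xB_{n-1})=t+u_n, \]
and
\begin{equation}\label{eq:count}
\dim B_n=\ell+s+\sum_{k\geq n}d_k+\sum_{k\leq n}u_k.
\end{equation}
Since \eqref{eq:count} is finite, $d_n=0$ for $n\gg0$ and $u_n=0$ for $n\ll0$. This proves (1). Now $d_n$ is nonincreasing by (a), and $d_n+u_{n+1}=N$ by (c), so $d_n$ decreases from $N$ to $0$. Hence there are integers $\nu_1,\dots,\nu_N$ with
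\[ d_n=\#\{i\mid\nu_i>n\},\qquad u_n=\#\{i\mid\nu_i<n\}. \]
Substituting these into \eqref{eq:count} gives (2).

Finally, for $j\gg0$ the space $\ker(x^j|_{B_n})$ has dimension at least $\ell$, and by \eqref{eq:onto} it lies in the image of every power of $y$. Thus $y^{2n}\colon B_{-n}\to B_n$ has rank at least $\ell$ for every $n\geq0$. This rank counts the $y$-bars containing $[-n,n]$, and for large $n$ these are the full ones.
\end{proof}

\subsection{The weight of a slope}\label{ssec:weight}

Choose $\beta$ with $\det(\alpha,\beta)=1$ and let $\beta_n=\beta+n\alpha$. These are all of the slopes at distance one from $\alpha$, and each $(\alpha,\beta_n,\beta_{n+1})$ is a triad. We abbreviate
\[ F_n^{\epsilon i}=\Phi^{\epsilon i}_{\alpha\beta_n},\qquad G_n^{ij}=\Phi^{ij}_{\beta_n\beta_{n+1}},\qquad H_n^{i\epsilon}=\Phi^{i\epsilon}_{\beta_n\alpha}, \]
and we set
\[ B_n=I_0(\beta_n)\oplus I_1(\beta_n). \]
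For $\epsilon\in\Z/2$, let $x_\epsilon\colon B_n\to B_{n+1}$ be the sum of the two maps $G^{ij}_n$ with $i+j+\epsilon=1$. Thus $x_1$ preserves labels and $x_0$ exchanges them.

Lemma~\ref{lem:relations}(4) says that
\[ G_{n+1}^{i,i+1}G_n^{ii}=\pm G_{n+1}^{i+1,i+1}G_n^{i,i+1}. \]
Fix the signs of the components of $x_0$. Each of these relations then links the sign of $G^{ii}_n$ to that of $G^{i+1,i+1}_{n+1}$. Starting from $n=0$ and working in both directions, we can choose the signs so that $x_0x_1=x_1x_0$. This makes $B=\bigoplus_nB_n$ a graded $\K[x_0,x_1]$-module.

\begin{lemma}\label{lem:hypotheses}
For each $\epsilon\in\Z/2$, the pair $(x,y)=(x_\epsilon,x_{\epsilon+1})$ satisfies the hypotheses of Lemma~\ref{lem:bars}, with $a=2\dim I_\epsilon(\alpha)$.
\end{lemma}

\begin{proof}
The exact triangles give
\begin{equation}\label{eq:ker-im}
\ker(x_\epsilon|_{B_n})=\bigoplus_i\img F_n^{\epsilon i},\qquad x_\epsilon B_{n-1}=\bigoplus_i\ker H_n^{i\epsilon},
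\end{equation}
as well as $\rank F_n^{\epsilon i}+\rank H_{n+1}^{j\epsilon}=\dim I_\epsilon(\alpha)$ whenever $i+j+\epsilon=1$. Summing over $i$ proves (c). The components of $x_{\epsilon+1}$ are the $G^{ij}_n$ with $i+j+\epsilon=0$. For these, Lemma~\ref{lem:relations}(2) gives
\[ G_n^{ij}F_n^{\epsilon i}=\pm F_{n+1}^{\epsilon j},\qquad H_{n+1}^{j\epsilon}G_n^{ij}=\pm H_n^{i\epsilon}, \]
and by \eqref{eq:ker-im} these imply (a) and (b), respectively.
\end{proof}

Let $t_\epsilon,\ell_\epsilon,s_\epsilon$ be the numbers that Lemma~\ref{lem:bars} assigns to $x_\epsilon$. In Lemma~\ref{lem:bars}(2), both $N$ and $\ell+s$ are determined by the function $n\mapsto\dim B_n$, so they do not depend on $\epsilon$. We may therefore define
\[ \norm\alpha=\dim I_\epsilon(\alpha)-t_\epsilon=\tfrac12N,\qquad m(\alpha)=\tfrac12(\ell_\epsilon+s_\epsilon),\qquad e_\epsilon(\alpha)=\tfrac12t_\epsilon. \]
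These depend only on the slope $\alpha$, since other choices merely shift the index $n$. For now $m$ and $e_\epsilon$ take values in $\frac12\Z_{\geq0}$. We also write
\[ e(\alpha)=e_0(\alpha)+e_1(\alpha),\qquad \phi(\alpha)=\tfrac12\big(\dim I_0(\alpha)+\dim I_1(\alpha)\big)=\norm\alpha+e(\alpha). \]

\begin{proposition}\label{prop:fan}
Let $\alpha$ and $\beta$ be primitive classes with $\Delta(\alpha,\beta)=1$.
\begin{enumerate}
\item We have $\dim I_\epsilon(\alpha)=\norm\alpha+2e_\epsilon(\alpha)$ and $2m(\alpha)\geq\ell_0+\ell_1\geq2e(\alpha)$.
\item There are $2\norm\alpha$ integers $\nu_i$ such that for all $n\in\Z$,
\[ \phi(\beta+n\alpha)=m(\alpha)+\frac12\sum_i|n-\nu_i|. \]
\item Both $\sum_{i,j}\rank\Phi^{ij}_{\alpha\beta}$ and $\sum_{i,j}\rank\Phi^{ji}_{\beta\alpha}$ are at least $2e(\alpha)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Lemma~\ref{lem:bars}(3) gives $s_1\geq\ell_0$, so $2m(\alpha)=\ell_1+s_1\geq\ell_0+\ell_1\geq t_0+t_1$, proving (1). Part (2) is Lemma~\ref{lem:bars}(2), with $n$ replaced by $-n$ if $\det(\alpha,\beta)=-1$. By \eqref{eq:ker-im}, the sums in (3) are $\sum_\epsilon\dim\ker(x_\epsilon|_{B_n})$ and $\sum_\epsilon\dim(B_n/x_\epsilon B_{n-1})$ for some $n$, so Lemma~\ref{lem:bars}(1) applies.
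\end{proof}

\section{The dimension formula}\label{sec:formula}

Our aim here is to show that $m$ is finitely supported and that $\norm\alpha=\sum_\gamma m(\gamma)\Delta(\alpha,\gamma)$. We measure the failure of $\norm\cdot$ to be linear on the cone spanned by a basis $\alpha,\beta$ of $H_1(T)$ by
\[ \rho(\alpha,\beta)=\norm\alpha+\norm\beta-\phi(\alpha+\beta)\in\tfrac12\Z. \]

\begin{lemma}\label{lem:positive}
We have $\rho(\alpha,\beta)\geq0$.
\end{lemma}

\begin{proof}
By symmetry we may assume that $\det(\alpha,\beta)=1$. Let $\gamma=\alpha+\beta$ and $\eta=\alpha+2\beta$, so that $(\alpha,\beta,\gamma)$ and $(\beta,\eta,\gamma)$ are triads. Given $i,j\in\Z/2$, label $\alpha,\beta,\gamma,\eta$ by $i,j,i+j,i$, respectively, and suppress these labels from the notation. The labels in each triad sum to zero. Setting
\[ u=\Phi_{\gamma\alpha}\Phi_{\eta\gamma},\qquad v=\Phi_{\beta\gamma}, \]
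we obtain from Lemma~\ref{lem:relations}(2) that
\[ v\,\Phi_{\alpha\beta}=\pm\Phi_{\alpha\gamma},\qquad\Phi_{\alpha\beta}\,u=\pm\Phi_{\gamma\beta}\Phi_{\eta\gamma}=\pm\Phi_{\eta\beta}. \]
Moreover, $v\,\Phi_{\alpha\beta}\,u=\pm\Phi_{\beta\gamma}\Phi_{\eta\beta}=0$ by Lemma~\ref{lem:relations}(3), applied to the triad $(\gamma,\beta,\eta)$. Thus the restriction of $v$ to $\img\Phi_{\alpha\beta}$ has rank equal to that of $\Phi_{\alpha\gamma}$, and its kernel contains $\img\Phi_{\eta\beta}$. This shows that
\[ \rank\Phi^{ij}_{\alpha\beta}\geq\rank\Phi^{i,i+j}_{\alpha\gamma}+\rank\Phi^{ij}_{\eta\beta}. \]
We sum over $i,j$ and apply Proposition~\ref{prop:fan}(3) at $\alpha$ and at $\beta$ to get
\[ \sum_{i,j}\rank\Phi^{ij}_{\alpha\beta}\geq2e(\alpha)+2e(\beta). \]
On the other hand, exactness gives
\[ \dim I_{1+i+j}(\gamma)=\dim I_i(\alpha)+\dim I_j(\beta)-2\rank\Phi^{ij}_{\alpha\beta}. \]
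Summing these four equations and dividing by $4$, we conclude that
\[ \phi(\gamma)\leq\phi(\alpha)+\phi(\beta)-e(\alpha)-e(\beta)=\norm\alpha+\norm\beta.\qedhere \]
\end{proof}

\begin{lemma}\label{lem:descent}
If $\gamma=\alpha+\beta$, then
\[ \rho(\alpha,\beta)\geq m(\gamma)+\rho(\alpha,\gamma)+\rho(\gamma,\beta)+\rho(\alpha+\gamma,\gamma)+\rho(\gamma,\gamma+\beta). \]
\end{lemma}

\begin{proof}
Since $\norm{\alpha+\gamma}\leq\phi(\alpha+\gamma)$, we have
\[ \rho(\alpha,\gamma)+\rho(\alpha+\gamma,\gamma)\leq\norm\alpha+2\norm\gamma-\phi(\alpha+2\gamma), \]
and likewise
\[ \rho(\gamma,\beta)+\rho(\gamma,\gamma+\beta)\leq\norm\beta+2\norm\gamma-\phi(\beta+2\gamma). \]
Now $\beta+2\gamma=-(\alpha-3\gamma)$, and $|2-\nu|+|{-3}-\nu|\geq5$ for all $\nu$. Proposition~\ref{prop:fan}(2), applied at $\gamma$, therefore gives
\[ \phi(\alpha+2\gamma)+\phi(\beta+2\gamma)\geq2m(\gamma)+5\norm\gamma. \]
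So the four values of $\rho$ on the right side of the lemma add up to at most
\[ \norm\alpha+\norm\beta-\norm\gamma-2m(\gamma)=\rho(\alpha,\beta)+e(\gamma)-2m(\gamma), \]
and $e(\gamma)\leq m(\gamma)$ by Proposition~\ref{prop:fan}(1).
\end{proof}

\begin{proposition}\label{prop:PL}
The function $m$ has finite support. Moreover, $H_1(T;\R)$ can be divided into finitely many rational cones, on each of which $\norm\cdot$ is the restriction of a linear function to the primitive classes.
\end{proposition}

\begin{proof}
The plane is covered by four cones spanned by bases of $H_1(T)$, so it suffices to work in one of these. Form the binary tree whose root is this basis, and in which the children of a node $(\alpha,\beta)$ are $(\alpha,\alpha+\beta)$ and $(\alpha+\beta,\beta)$. Each primitive class in the interior of the cone equals $\alpha+\beta$ for exactly one node.

By Lemmas~\ref{lem:positive} and \ref{lem:descent} and induction on depth, the weights of all of these classes sum to at most the value of $\rho$ at the root. Positive weights are at least $\frac12$, so there are only finitely many of them.

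We claim next that only finitely many nodes have $\rho>0$. The parent of such a node also has $\rho>0$, so otherwise there would be an infinite path from the root along which $\rho$ is positive. Along this path $\rho$ is nonincreasing and takes values in $\frac12\Z$, so it is eventually a positive constant. From then on the path cannot change direction. Indeed, if it passed from $(\alpha,\beta)$ to $(\alpha,\gamma)$ to $(\alpha+\gamma,\gamma)$, or from $(\alpha,\beta)$ to $(\gamma,\beta)$ to $(\gamma,\gamma+\beta)$, then Lemma~\ref{lem:descent} would say that this constant is at least twice itself. Up to symmetry, the path thus ends with the nodes $(\alpha,\beta+n\alpha)$, for some fixed $\alpha,\beta$ and all $n\geq0$. But
\[ \rho(\alpha,\beta+n\alpha)\leq\norm\alpha+\phi(\beta+n\alpha)-\phi(\beta+(n+1)\alpha), \]
and the right side vanishes for $n\gg0$ by Proposition~\ref{prop:fan}(2). This contradiction proves the claim.

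Beyond some depth, then, every node has $\rho(\alpha,\beta)=0$. At such a node $m(\alpha+\beta)=0$ by Lemma~\ref{lem:descent}, hence $e(\alpha+\beta)=0$, and so
\[ \norm{\alpha+\beta}=\phi(\alpha+\beta)=\norm\alpha+\norm\beta. \]
By induction, $\norm\cdot$ is linear on the cone of each node at that depth.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dimension}, apart from its last sentence]
By Proposition~\ref{prop:PL}, $\norm\cdot$ extends to an even, continuous function on $H_1(T;\R)$ which is linear on each of finitely many rational cones. Given any such function $g$ and a basis $\gamma,\beta$ of $H_1(T)$, the quantity
\[ \kappa_g(\gamma)=g(n\gamma+\beta)+g(n\gamma-\beta)-2n\,g(\gamma) \]
is constant for $n\gg0$. It vanishes if and only if the linear functions on the two sides of the ray through $\gamma$ agree.

For $n\gg0$, the slopes $\beta\pm n\gamma$ have weight zero, so $\norm\cdot$, $\phi$, $\dim I_0$, and $\dim I_1$ all agree there. Proposition~\ref{prop:fan}(2) then gives $\kappa_{\norm\cdot}(\gamma)=2m(\gamma)$. For $g=\Delta(\cdot,\gamma')$, we have $\kappa_g(\gamma)=2$ if $\gamma=\pm\gamma'$ and $\kappa_g(\gamma)=0$ otherwise. It follows that
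\[ \norm\cdot-\sum_\gamma m(\gamma)\Delta(\cdot,\gamma), \]
where the sum is over slopes, is linear on the whole plane. It is also even, so it is zero. Together with Proposition~\ref{prop:fan}(1), this proves the formula and the inequality $e_0+e_1\leq m$. Any other functions as in the theorem would give the same piecewise linear function at all but finitely many slopes, hence everywhere, and so the same values of $\kappa$. This proves uniqueness.

It remains to check integrality. The dimensions in an exact triangle have even sum, so
\begin{equation}\label{eq:mod2}
\dim I_{\epsilon+1}(\beta+(k+1)\gamma)-\dim I_0(\beta+k\gamma)\equiv\dim I_\epsilon(\gamma)\pmod2
\end{equation}
for all $k$ and $\epsilon$. For $k\gg0$ the left side equals $\norm\gamma$, so $2e_\epsilon(\gamma)=\dim I_\epsilon(\gamma)-\norm\gamma$ is even. Taking $\epsilon=1$ and summing \eqref{eq:mod2} over $-n\leq k<n$ shows that $\dim I_0(\beta+n\gamma)\equiv\dim I_0(\beta-n\gamma)$ mod 2. Hence $2m(\gamma)=\kappa_{\norm\cdot}(\gamma)$ is even as well.
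\end{proof}

\section{Exceptional slopes}\label{sec:exceptional}

The next proposition completes the proof of Theorem~\ref{thm:dimension}. We keep the notation of Section~\ref{ssec:weight}.

\begin{proposition}\label{prop:exceptional}
Suppose that $d=d(\alpha)$ is finite.
\begin{enumerate}
\item If $\K$ has characteristic zero, then $e(\alpha)=0$.
\item If $\K$ has characteristic $p>2$ and $p\nmid d$, then $2e(\alpha)\leq m(\alpha)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $j\geq1$ be arbitrary in case (1), and let $j=1$ in case (2). Fix $\epsilon$ and $n$. We will show that
\begin{equation}\label{eq:divisible}
\ker(x_\epsilon|_{B_{n+j}})\subset x_\epsilon^jB_n.
\end{equation}

Write $X_k=W_{\alpha\beta_k}$. Since $d\,c_\alpha$ is nullhomologous in $M(\alpha)$, there is a class $\Sigma\in H_2(X_n;\Z)$ which runs $d$ times over the 2-handle. The diffeomorphism
\[ X_n\cup W_{\beta_n\beta_{n+1}}\cong X_{n+1}\#\CPbar \]
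of \eqref{eq:blowdown} amounts to sliding this handle over its $(-1)$-framed meridian. It takes $\Sigma$ to $\Sigma'\pm dE$, where $\Sigma'\in H_2(X_{n+1};\Z)$ again runs $d$ times over the 2-handle. Repeating this $j$ times, and orienting the exceptional spheres suitably, we get
\[ X_n\cup W_{\beta_n\beta_{n+1}}\cup\dots\cup W_{\beta_{n+j-1}\beta_{n+j}}\cong X_{n+j}\mathbin{\#}j\,\CPbar,\qquad\Sigma=\Sigma^{(j)}+d(E_1+\dots+E_j), \]
with $\Sigma^{(j)}\in H_2(X_{n+j};\Z)$.

Let $F_n^{\epsilon i}(\Sigma^j)$ be the map obtained from $F^{\epsilon i}_n$ by inserting $j$ copies of $\mu(\Sigma)$. By the composition law, $x_\epsilon^j\circ F_n^{\epsilon i}(\Sigma^j)$ is, up to sign, the map of this composite cobordism with $\Sigma^j$ inserted. The labels sum to $1$ at each of the $j$ blow-downs. So by \eqref{eq:wS}, the bundle set is homologous to that of $F_{n+j}^{\epsilon i'}$ plus $E_1+\dots+E_j$, where $i'=i+j(1+\epsilon)$.

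Now expand $\big(\Sigma^{(j)}+d(E_1+\dots+E_j)\big)^j$. By (F5), every monomial which omits some $E_k$ contributes zero. The only other monomial is $E_1\cdots E_j$, whose coefficient is $j!\,d^j$, and so (F5) gives
\[ x_\epsilon^j\circ F_n^{\epsilon i}(\Sigma^j)=\pm\,j!\,d^j\,F_{n+j}^{\epsilon i'}. \]
The scalar $j!\,d^j$ is nonzero in $\K$, and $i'$ takes both values as $i$ does. Thus \eqref{eq:divisible} follows from \eqref{eq:ker-im}.

If an $x_\epsilon$-bar of length at most $j$ ended at $n+j$, then its last generator would violate \eqref{eq:divisible}. In case (1) there are therefore no finite bars, so $t_0=t_1=0$. In case (2) all finite bars have length at least $2$, so $\ell_\epsilon\geq2t_\epsilon$, and Proposition~\ref{prop:fan}(1) gives
\[ 2m(\alpha)\geq\ell_0+\ell_1\geq2(t_0+t_1)=4e(\alpha).\qedhere \]
\end{proof}

\section{The parity of the weights}\label{sec:parity}

We first reduce Theorem~\ref{thm:parity} to its first part, which we restate as follows.

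\begin{proposition}\label{prop:even}
If $\alpha$ is an even slope with $e(\alpha)=0$, then $m(\alpha)$ is even.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:parity}]
Part (1) is Proposition~\ref{prop:even}, and part (2) follows from it and Proposition~\ref{prop:exceptional}(1). In part (3), suppose that $m(\alpha)=1$. Then the integer $e(\alpha)$ is zero by Proposition~\ref{prop:exceptional}(2), and this contradicts part (1).
\end{proof}

To prove Proposition~\ref{prop:even}, we will find a graded vector space of dimension $m(\alpha)$ with an automorphism of degree $2$. The hypothesis that $\alpha$ is even enters through the following lemma, in which we again use the notation of Section~\ref{ssec:weight}.

\begin{lemma}\label{lem:sigma}
If $\alpha$ is even, then there are isomorphisms $\sigma_n\colon I_1(\beta_n)\to I_0(\beta_n)$ such that
\[ \sigma_{n+1}G_n^{11}=\pm G_n^{00}\sigma_n, \]
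and such that the homogeneous maps $G_n^{00}$ and $\sigma_{n+1}G_n^{01}$ from $I_0(\beta_n)$ to $I_0(\beta_{n+1})$ have degrees which differ by $2$ mod $4$.
\end{lemma}

\begin{proof}
Let $C\subset M$ be a properly embedded, possibly nonorientable surface whose boundary is a curve of slope $\alpha$. Since $\Delta(\alpha,\beta_n)=1$, there is an annulus $A_n\subset V_{\beta_n}$ from $\partial C$ to the core. The chain $C+A_n$ then has boundary $c_{\beta_n}$, and we let $\sigma_n$ be the isomorphism that it induces by (F1).

The maps $\sigma_{n+1}G_n^{11}$ and $G_n^{00}\sigma_n$ are both induced by $W=W_{\beta_n\beta_{n+1}}$. Their bundle sets differ by $C\times\{0,1\}$ plus a chain in $B^4$. After adding the boundary of $C\times[0,1]$, this difference becomes a cycle in $B^4$, so it is nullhomologous. The first claim now follows from (F1).

The bundle sets for $G^{00}_n$ and $\sigma_{n+1}G^{01}_n$ differ by the cycle $C+A_{n+1}+D_{\beta_{n+1}}$. For any $\tau\in(0,1)$, its class $\xi\in H_2(W;\Z/2)$ is also represented by the union of $C\times\{\tau\}$ with a surface in $B^4$ bounded by $\partial C\times\{\tau\}$. Two such representatives with $\tau\neq\tau'$ meet only in $B^4$. Hence $\xi\cdot\xi$ is the mod 2 linking number of $\partial C\times\{\tau\}$ and $\partial C\times\{\tau'\}$ in
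\[ S^3=V_{\beta_n}\cup(T\times[0,1])\cup V_{\beta_{n+1}}. \]
These are parallel curves on a Heegaard torus which meet the meridian of each solid torus once, so their linking number is $\pm1$. The second claim follows from (F2).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:even}]
Since $e(\alpha)=0$, neither $x_0$ nor $x_1$ has any finite bars. Thus there are exactly $2m(\alpha)$ full $x_1$-bars, and by Lemma~\ref{lem:bars}(1), both $x_0$ and $x_1$ are injective on $B_n$ for all $n\gg0$. For such $n$, let
\[ P_n=\bigcap_{j\geq0}x_1^jB_{n-j}\subset B_n. \]
This is spanned by the degree-$n$ generators of those $x_1$-bars which are unbounded below. No bar ends at or after $n$, so these are the full bars. Hence $\dim P_n=2m(\alpha)$, and $x_1\colon P_n\to P_{n+1}$ is an isomorphism. The map $x_0$ commutes with $x_1$, so it sends $P_n$ into $P_{n+1}$, and being injective it does so isomorphically.

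Because $x_1=G^{00}\oplus G^{11}$ is a sum of homogeneous maps which preserve labels, we have $P_n=P_n^0\oplus P_n^1$, where $P_n^i$ is a $\Z/4$-graded subspace of $I_i(\beta_n)$. By the first claim of Lemma~\ref{lem:sigma}, $\sigma_n$ maps $P_n^1$ isomorphically onto $P_n^0$. In particular, $\dim P_n^0=m(\alpha)$.

We now have two isomorphisms
\[ G_n^{00},\ \ \sigma_{n+1}G_n^{01}\colon P_n^0\to P_{n+1}^0, \]
whose degrees differ by $2$, by Lemma~\ref{lem:sigma}. Composing one with the inverse of the other gives an automorphism of $P^0_n$ of degree $2$. It identifies the summands in gradings $0$ and $1$ with those in gradings $2$ and $3$, so $m(\alpha)=\dim P_n^0$ is even.
\end{proof}

\end{document}
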